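\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{rems*}{Remarks}
\newcommand{\hyp}{{\mathbb H}}
\newcommand{\ints}{{\mathbb Z}}
\newcommand{\comp}{{\mathbb C}}
\newcommand{\cB}{{\mathcal B}^\Gamma}
\newcommand{\cQ}{{\mathcal Q}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Hall conductivity and spectral gaps]
{Hall Conductivity and Spectral Gaps on the Hyperbolic Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carey, Hannabuss, Mathai and McCann proved that the Hall conductivity of a
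periodic Hamiltonian on the hyperbolic plane, at an energy in a spectral gap,
is $2(g-1)$ times an integer. We bound this integer in terms of the width
$\delta$ of the gap, without assuming periodicity. In the discrete model it is
$O(\log(1/\delta))$, and this is optimal. In the continuous model it is
$O(\log^3(1/\delta))$, and arbitrarily weak periodic potentials produce every
integer. We also prove that, for every genus $g\ge2$ and every flux, the
spectrum of the Harper operator is a single interval and is purely absolutely
continuous. This disproves their Discrete Ten Dry Martini conjecture.
\end{abstract}

\maketitle

\section{Introduction}

When a planar conductor is placed in a perpendicular magnetic field and its
Fermi energy lies in a spectral gap, its transverse conductivity is an integer.
Non-commutative geometry explains this by identifying the conductivity with a
Fredholm index \cite{BES}. Carey, Hannabuss, Mathai and McCann \cite{CHMM}
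carried the explanation over to the hyperbolic plane $\hyp$. In this paper we
ask which integers occur there, and in which gaps.

We first recall their setting. Let $\Gamma$ be the fundamental group of a closed
surface of genus $g\ge 2$, acting on $\hyp$. The continuous model is the operator
$$H=(d-i\eta)^*(d-i\eta)+V$$
with a $\Gamma$-invariant field $d\eta$ and potential $V$. The discrete model is
Sunada's Harper operator \cite{Sun}, in which an electron hops along the edges of
the Cayley graph of $\Gamma$ with flux $2\pi\theta$ through each face. The main
theorem of \cite{CHMM} says that in both models the Hall conductivity of the
spectral projection $P$ below a gap has the form
$$\sigma_H(P)=2(g-1)\,m,\qquad m\in\ints .$$
It was extended to disordered samples and to gaps in extended states in
\cite{CHM}, and to orbifolds in \cite{MM}. Coarse index theory gives an integer
invariant with no periodicity at all \cite{LT}. As far as we know, no bound for
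$m$ in terms of the gap has been given in this setting. (The paper \cite{CHM}
also states a finiteness theorem for gaps in extended states, which it
distinguishes from gaps in the spectrum. We do not use it.)

In Section 2 we express $m$ as an index which is defined for any gapped local
Hamiltonian, periodic or not. Our main results, in Sections 4 and 5, are that if
the Fermi energy is at distance at least $\delta$ from the spectrum, then
$$|m|\le Cn\log(2/\delta)$$
for every bounded finite range Hamiltonian with $n$ orbitals per site, and
$$|m|\le C\log^3(2/\delta)$$
in the continuous model with any bounded field and potential. Thus a lattice gap
is exponentially small in its Hall conductivity. On the Euclidean plane, by
contrast, $m$ can be of order $1/\delta$. The proofs start from Laughlin's flux
insertion, in the form given in \cite{DS}. The new ingredients are an identity
which turns the level crossings into eigenvalues of a single compact operator,
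and a random choice, made in Section 3, of the geodesic which carries the flux to
infinity.

One would like a bound that does not involve the gap. In Section 6 we show that
there is none. For lattice Hamiltonians we construct non-periodic examples which
attain the first bound up to a constant, in both $n$ and $\delta$. In the
continuous model we show that every element of $2(g-1)\ints$ is the conductivity
of a gap opened in the lowest Landau level by an arbitrarily weak periodic
potential. The gaps opened by strong potential wells, in comparison, have
conductivity zero \cite{KMS}.

In Section 7 we turn to the Harper operator itself. It was shown in \cite{CHMM}
to have finitely many gaps when $\theta$ is rational, and conjectured there to
have Cantor spectrum when $\theta$ is irrational. This is the \emph{Discrete Ten
Dry Martini Problem}; its Euclidean counterpart is a theorem \cite{AJ}. We prove
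that for every $g\ge2$ and every $\theta$ the spectrum is one interval and is
purely absolutely continuous. So the conjecture is false, and the only gap
projections of this operator are $0$ and $1$. Numerical work had found no
self-similarity in hyperbolic Hofstadter spectra \cite{MVV}. The closest rigorous
results we know are at zero field: Nachmias \cite{Na} proved that regular tilings
have no $\ell^2$ eigenfunctions, and Becker and Oltman \cite{BO} found absolutely
continuous spectrum for Anderson models on the tiling $\{4,5\}$. Our result
appears to be new even for $\theta=0$.

Three questions are left open. We do not know the best power of the logarithm in
the continuous model. We do not know whether the logarithm is needed for
\emph{periodic} lattice Hamiltonians. Finally, we do not decide the continuous
version of the Ten Dry Martini Problem.

\section{The Hall conductivity as an index}

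\subsection{The two models}
Fix an origin $o\in\hyp$ and write $|x|=d(o,x)$. We write $s_k$ for singular
values and $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

In the \emph{discrete model}, $X\subset\hyp$ has at most $N_0$ points in any unit
ball, and $H$ is a self-adjoint operator on $\ell^2(X;\comp^n)$ with $\|H\|\le1$
and $H(x,y)=0$ for $d(x,y)>r$. Integrals over sites mean sums over $X$. Constants
depend only on $N_0$ and $r$.

In the \emph{continuous model}, $H=\nabla^*\nabla+V$ on $L^2(\hyp)$, where
$\nabla=d-i\eta$, the real form $\eta$ is smooth, and $V$ is real and measurable.
We assume $|d\eta|,|V|\le M$ and consider energies $|E|\le M$. Constants depend
only on $M$.

In both models the Fermi energy $E$ is at distance at least $\delta\in(0,1]$ from
$\spec H$, and $P$ is the spectral projection below $E$. We call $H$
\emph{periodic} if it commutes with a projective action of $\Gamma$ by magnetic
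translations; in the discrete model we then take $X=\Gamma o$.

For projections whose difference is compact put
$$\ind(P,Q)=\dim\ker(P-Q-1)-\dim\ker(P-Q+1).$$
By \cite{ASS1} this integer is additive and is constant under norm continuous
deformations. It equals $\Tr(P-Q)^3$ when $(P-Q)^3$ is of trace class. For a
unitary $u$, the integer $-\ind(P,uPu^*)$ is the Fredholm index of $PuP$ on the
range of $P$.

For $a\in\hyp$ let $u_a(x)=e^{i\vartheta(x)}$, where $\vartheta$ is the polar
angle at $a$. The angle subtended at $a$ by a geodesic segment $[x,y]$ is at most
$Ce^{-d(a,[x,y])}$, and so
\begin{equation}\label{angle}
|u_a(x)-u_a(y)|\le Ce^{-d(a,[x,y])}.
\end{equation}
The resolvent of $H$ is locally compact, and by \eqref{angle} it commutes with
$u_a$ modulo compact operators. The same is then true of $P$, and we define
$$\Ind P=\ind(P,u_aPu_a^*).$$
This does not depend on $a$, because $u_aP$ is norm continuous in $a$ modulo
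compact operators. It is unchanged by a compact perturbation of $P$.

\subsection{The area cocycle}
Let $\mathcal F$ be a compact fundamental domain for $\Gamma$. The Hall
conductivity of \cite{CHMM} is the pairing with Connes' area cocycle, which we
normalise as
$$\sigma_H(P)=2i\int_{\mathcal F}\!\int\!\!\int\Area(x,y,z)\,
\tr\big(P(x,y)P(y,z)P(z,x)\big)\,dz\,dy\,dx .$$
Here $\Area$ is the signed area of the geodesic triangle. The next proposition
follows the arguments of \cite{Co} and \cite{ASS2}. It needs no gap, only a first
moment.

\begin{prop}\label{area}
Let $P$ be a projection which commutes with the projective action of $\Gamma$,
and whose kernel satisfies
$\int_{\mathcal F}\int(1+d(x,y))|P(x,y)|^2\,dy\,dx<\infty$. Then $\Ind P$ is
defined and $\sigma_H(P)=2(g-1)\Ind P$.
\end{prop}

\begin{proof}
The operator $A_a=P-u_aPu_a^*$ has kernel $(1-u_a(x)\overline{u_a(y)})P(x,y)$.
By \eqref{angle},
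$\sum_{\gamma\in\Gamma}|u_{\gamma a}(x)-u_{\gamma a}(y)|^2\le C(1+d(x,y))$.
Hence $\|A_a\|_2$ is bounded uniformly in $a$. So $\Ind P=\Tr A_a^3$, and the
triple integral for this trace converges absolutely, with a uniform bound.

Let $\alpha_1,\alpha_2,\alpha_3\in(-\pi,\pi)$ be the signed angles subtended at
$a$ by the sides of the triangle $xyz$. The product of the three phase factors in
$\Tr A_a^3$ is $2i\sum\sin\alpha_j$. Each $\sin\alpha_j-\alpha_j$ is integrable
in $a$ and is odd under reflection in the corresponding side, while
$\sum\alpha_j$ is $2\pi$ times the winding number of the triangle about $a$. The
integral of the product over $a\in\hyp$ is therefore $4\pi i\Area(x,y,z)$.

Now integrate $\Tr A_a^3$ over $a\in\mathcal F$, which has area $4\pi(g-1)$. By
invariance we may restrict $x$ to $\mathcal F$ instead and let $a$ range over
$\hyp$. This gives $4\pi(g-1)\Ind P=2\pi\sigma_H(P)$.
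\end{proof}

Gap projections of periodic Hamiltonians satisfy the hypothesis, by the
Combes--Thomas estimate. So for them $\Ind P$ is the integer $m$ of the
Introduction.

\subsection{Two counting lemmas}
The first is a standard property of spectral flow.

\begin{lemma}\label{flow}
Let $H_t$, $0\le t\le1$, be self-adjoint and uniformly bounded below, with
resolvents which are norm continuous in $t$ and differ by compact operators. Let
$E\notin\spec H_0\cup\spec H_1$, and let $P_t$ be the spectral projection of $H_t$
below $E$. Then
$$|\ind(P_0,P_1)|\le\sum_t\dim\ker(H_t-E).$$
If the only crossing is that of a simple eigenvalue which passes from one side of
$E$ to the other, then $\ind(P_0,P_1)=\pm1$.
\end{lemma}

\begin{proof}
We may assume that the sum is finite. The energy $E$ is never in the essential
spectrum, and $\ind(P_0,P_t)$ is locally constant away from the crossings. Near a
crossing $t_0$, the spectral projections of $H_t$ below $E-\epsilon$ and on
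$[E-\epsilon,E+\epsilon]$ are continuous for small $\epsilon$, and the second has
rank $\dim\ker(H_{t_0}-E)$. Up to sign, the jump at $t_0$ is the change in the
number of eigenvalues in $[E-\epsilon,E)$.
\end{proof}

\begin{lemma}\label{weyl}
Let $K$ be compact, with $\|K\|\le\Lambda$ and $s_{k+1}(K)\le(17\Lambda)^{-1}$.
Then $K$ has fewer than $2k$ eigenvalues of modulus at least $1/4$, counted with
multiplicity.
\end{lemma}

\begin{proof}
Otherwise Weyl's inequality
$\prod_{j\le2k}|\lambda_j|\le\prod_{j\le2k}s_j$ would give $16^{-k}\le17^{-k}$.
\end{proof}

\section{The geometry of a random geodesic}

A point $a$ on a geodesic $\ell$ divides it into two rays $\ell_\pm$. Let $S_\pm$
be the set of sites within distance $r$ of $\ell_\pm$, where $r=1$ in the
continuous model. The next lemma is where the exponential growth of $\hyp$ is
used. It says that an operator, however slowly its kernel decays, hardly connects
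the two ends of a typical geodesic.

\begin{lemma}\label{geod}
Let $G$ be a self-adjoint operator with $\|1_BG\|_2^2\le Q$ for every unit ball
$B$. There are a geodesic $\ell$ and a point $a\in\ell$ with $|a|\le1$ such that
$$\|1_{\{|x|\ge R\}}1_{S_+}G\,1_{S_-}\|_2^2\le CQe^{-R/2}
\qquad\text{for all }R\ge0 .$$
In the discrete model we can also arrange that $\ell$ misses $X$ and that $a$
lies on no segment joining two points of $X$.
\end{lemma}

\begin{proof}
Choose the endpoints $\xi_\pm$ of $\ell$ independently and uniformly from two
fixed opposite arcs of the boundary circle, so short that $\ell$ passes within
distance $1/2$ of $o$. For any $a\in\ell$ with $|a|\le1$, the set $S_\pm$ lies in
the $(r+1)$-neighbourhood $S'_\pm$ of the ray $[o,\xi_\pm)$. A point $x$ belongs
to $S'_\pm$ with probability at most $Ce^{-|x|}$. By independence, the expectation
of $\int_{S'_+}\int_{S'_-}e^{|x|/2}|G(x,y)|^2$ is at most
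$$C\!\int\!\!\int e^{-|x|/2-|y|}|G(x,y)|^2
\le C\!\int\!\!\int\big(e^{-3|x|/2}+e^{-3|y|/2}\big)|G(x,y)|^2\le CQ ,$$
since balls of radius $R$ have area $O(e^R)$. So the required bound holds with
positive probability. Almost surely $\ell$ misses $X$, and then only countably
many choices of $a$ are excluded.
\end{proof}

From now on $\vartheta\in(0,2\pi)$ is the polar angle at $a$ measured from
$\ell_+$, and the \emph{left} side of $\ell$ is the set $0<\vartheta<\pi$.

\section{The discrete model}

\begin{thm}\label{disc}
In the discrete model, $|\Ind P|\le Cn\log(2/\delta)$. In particular, if $H$ is
periodic then $\sigma_H(P)=2(g-1)m$ for an integer $m$ with
$|m|\le Cn\log(2/\delta)$.
\end{thm}

\begin{proof}
We may assume $|E|\le1$. Put $T=H-E$ and $G=T^{-1}$, and choose $\ell$ and $a$ by
Lemma \ref{geod} with $Q=N_0n\delta^{-2}$.

1. \emph{Flux insertion.} Let $\angle(x,y)\in(-\pi,\pi)$ be congruent to
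$\vartheta(x)-\vartheta(y)$ modulo $2\pi$, and put
$H_t(x,y)=e^{it\angle(x,y)}H(x,y)$. This family is norm continuous, $H_t-H$ is
compact, and $H_1=u_aHu_a^*$. By Lemma \ref{flow} it suffices to bound
$\sum_{0<t<1}\dim\ker(H_t-E)$.

Let $\chi$ be the indicator of the left side of $\ell$. Write
$\chi H(1-\chi)=J_++J_-$, where $J_\pm$ consists of the hops whose geodesic
segments cross $\ell_\pm$. Then $\|J_\pm\|\le C$ and
$J_\pm=1_{S_\pm}J_\pm1_{S_\pm}$. With $w=e^{2\pi it}$ we have
\begin{equation}\label{Tw}
T_w:=e^{-it\vartheta}(H_t-E)e^{it\vartheta}=T+(w-1)J_++(\bar w-1)J_+^* .
\end{equation}

2. \emph{The crossings as eigenvalues.} Conjugation by $D=\bar w\chi+1-\chi$
moves the twist to the other ray:
$$DT_wD^*=T+(\bar w-1)J_-+(w-1)J_-^* .$$
Suppose that $T_w\psi=0$, and put $\psi'=D\psi$ and $j_\pm=J_\pm-J_\pm^*$. Since
$J_\pm\psi'=J_\pm\psi$ and $J_\pm^*\psi'=\bar wJ_\pm^*\psi$, the two displayed
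formulae give
$$T\psi=(1-w)j_+\psi',\qquad T\psi'=(1-\bar w)j_-\psi .$$
Hence
$$\psi=|1-w|^2K\psi,\qquad\text{where}\quad K=Gj_+Gj_- .$$
The operator $K$ does not depend on $w$. The eigenvalue $|1-w|^{-2}$ is at least
$1/4$ and arises from at most two values of $t$. So $|\Ind P|$ is at most twice
the number of eigenvalues of $K$ of modulus at least $1/4$.

3. \emph{Counting the eigenvalues.} We have $\|K\|\le\Lambda=C\delta^{-2}$. For
$R\ge1$ write
$$K=Gj_+1_{\{|x|<R\}}Gj_-+Gj_+1_{\{|x|\ge R\}}Gj_- .$$
The first term has rank at most $CnR$, because $S_+$ is a neighbourhood of a ray.
By Lemma \ref{geod} the second has Hilbert--Schmidt norm at most
$C\sqrt n\,\delta^{-2}e^{-R/4}$, so its $n$-th singular value is at most
$C\delta^{-2}e^{-R/4}$. Therefore $K$ is compact, and
$s_{k+1}(K)\le C\delta^{-2}e^{-R/4}$ for some $k\le CnR$. Take $R$ to be a large
multiple of $\log(2/\delta)$ and apply Lemma \ref{weyl}. The last assertion
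follows from Proposition \ref{area}.
\end{proof}

\section{The continuous model}

\begin{thm}\label{cont}
In the continuous model, $|\Ind P|\le C\log^3(2/\delta)$. In particular, if $H$
is periodic then $\sigma_H(P)=2(g-1)m$ for an integer $m$ with
$|m|\le C\log^3(2/\delta)$.
\end{thm}

Two changes to the previous argument are needed. We must keep away from the flux
tube, and we must find a substitute for the finite number of orbitals.

\subsection{Two analytic lemmas}
Let $\Omega=\{|x|>4\}$ and let $H'$ be the Dirichlet realisation of $H$ on
$\Omega$. Extension by zero embeds its form domain $\cQ'$ in the form domain
$\cQ$ of $H$. Put $c=2M+2$. On a ball of bounded radius we use the radial gauge,
in which $|\eta|\le C$. We also use the identity
\begin{equation}\label{ims}
\re\langle\nabla(\varphi^2\psi),\nabla\psi\rangle
=\|\nabla(\varphi\psi)\|^2-\|\psi\,d\varphi\|^2
\end{equation}
for real cut-off functions $\varphi$.

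\begin{lemma}\label{dir}
There is an $E'$ with $|E'-E|\le\delta/2$ and
$\|(H'-E')^{-1}\|\le C\delta^{-2}$. The spectral projection of $H'$ below $E'$
differs from $P$ by a compact operator.
\end{lemma}

\begin{proof}
Give $\cQ$ the form of $H+c$ as inner product, and let $\iota$ be the inclusion
of $\cQ\ominus\cQ'$ into $L^2$. Then
$(H+c)^{-1}-\big((H'+c)^{-1}\oplus0\big)=\iota\iota^*$.

A vector $\psi\in\cQ\ominus\cQ'$ is orthogonal to $\varphi^2\psi$, where
$\varphi=0$ for $|x|\le4$ and $\varphi=1$ for $|x|\ge5$. By \eqref{ims} this gives
$\|\psi\|\le C\|1_{\{|x|<5\}}\psi\|$. Divide this disc into $k$ cells of diameter
$O(k^{-1/2})$ and apply the Poincar\'e inequality to those $\psi$ which have mean
zero on every cell. We find $s_k(\iota)\le Ck^{-1/2}$, and so
$s_k(\iota\iota^*)\le C/k$.

The image of $[E-\delta/2,E+\delta/2]$ under $x\mapsto(x+c)^{-1}$ is at distance
at least $\delta/C$ from the spectrum of $(H+c)^{-1}$. By the min-max principle,
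$H'$ therefore has at most $C/\delta$ eigenvalues in this interval, and no other
spectrum there. This provides $E'$. The last assertion holds because the
resolvents differ by a compact operator.
\end{proof}

Put $T=H'-E'$ and $G=T^{-1}$. The next lemma is an iterated Caccioppoli
inequality of the kind used in \cite{BH}. A subscript on a norm indicates the
domain of integration.

\begin{lemma}\label{cacc}
There is an $r_0\in(0,1/8]$ with the following property. Let $B'\subset B$ be
concentric balls of radii $r_0$ and $2r_0$, and let $N\ge0$ be an integer. There
are at most $CN^2$ linear conditions such that every $\psi\in\cQ'$ which satisfies
them, and solves $T\psi=0$ in $B\cap\Omega$, obeys
$$\|\psi\|_{B'}+\|\nabla\psi\|_{B'}\le C2^{-N}\|\psi\|_B .$$
\end{lemma}

\begin{proof}
Test the equation against $\varphi^2\psi$, with $\varphi$ supported in $B$. For
small $r_0$, the identity \eqref{ims} and the Poincar\'e inequality on $B$ give
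$\|\varphi\psi\|_{H^1}\le C\|\psi\,d\varphi\|$. This proves the case $N=0$.

For $N\ge1$ take balls $B_0\supset\dots\supset B_N=B'$ with equally spaced radii
from $3r_0/2$ to $r_0$, and put $e_i=\|\psi\|_{H^1(B_i)}$. Then
$e_0\le C\|\psi\|_B$ and $e_{i+1}\le CN\|\psi\|_{B_i\setminus B_{i+1}}$. Cut each
shell $B_i\setminus B_{i+1}$ into $O_\epsilon(N)$ polar rectangles with sides
comparable to $\epsilon/N$, and require $\psi$ to have mean zero on each. Then
$\|\psi\|_{B_i\setminus B_{i+1}}\le C\epsilon N^{-1}e_i$. For a small fixed
$\epsilon$ we obtain $e_{i+1}\le e_i/2$.
\end{proof}

\subsection{Proof of Theorem \ref{cont}}
By the diamagnetic inequality $\|1_B(H'+c)^{-1}\|_2\le C$ for unit balls $B$. So
Lemma \ref{geod} applies to $G$ with $Q=C\delta^{-4}$. We intersect the resulting
sets $S_\pm$ with $\Omega$, after which they are disjoint.

Let $H_t$ be the Dirichlet operator on $\Omega$ with $\eta$ replaced by
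$\eta+t\,d\vartheta$. The form $d\vartheta$ is smooth and bounded on $\Omega$ and
tends to zero at infinity, and $H_1=u_aH'u_a^*$. By Lemmas \ref{flow} and
\ref{dir},
$$|\Ind P|\le\sum_{0<t<1}\dim\ker(H_t-E').$$

Let $\chi$ be a smooth function of the signed distance to $\ell$ which, beyond
distance $1/2$, equals $1$ on the left and $0$ on the right. Put
$j_\pm=1_{S_\pm}[T,\chi]$. These are first order operators with bounded
coefficients, so $\|j_\pm G\|\le C\delta^{-2}$.

Suppose that $(H_t-E')\phi=0$, and let $w=e^{2\pi it}\ne1$. Define $f_1$ and $f_2$
to be $e^{-it\vartheta}\phi$, with $\vartheta$ taken in $(-\pi/2,3\pi/2)$ and in
$(\pi/2,5\pi/2)$ respectively. Both solve $Tf=0$ away from their cuts. We have
$f_1=f_2$ on $S_-$ and $f_1=wf_2$ on $S_+$. The functions
$$\psi=\chi f_1+(1-\chi)f_2,\qquad\psi'=\bar w\chi f_1+(1-\chi)f_2$$
lie in the domain of $T$ and together determine $\phi$. Since $\psi=f_2$ on $S_-$
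and $\psi'=f_2$ on $S_+$, they satisfy
$$T\psi=(w-1)j_+\psi',\qquad T\psi'=(\bar w-1)j_-\psi .$$
Thus $\phi\mapsto j_+\psi'$ is injective, and its image consists of eigenvectors of
$$K=j_+Gj_-G\,1_{S_+}$$
with eigenvalue $|1-w|^{-2}$. As before it remains to count the eigenvalues of $K$
of modulus at least $1/4$. Here $\|K\|\le\Lambda=C\delta^{-4}$ and
$s_k(K)\le C\delta^{-2}s_k(j_+G1_{S_-})$.

If $v$ is supported in $S_-$, then $Gv$ solves the homogeneous equation in $S_+$.
Cover the support of $j_+$ by balls of radius $r_0$ centred in it, whose doubles
have bounded overlap. The doubles meet $\Omega$ inside $S_+$, and at most $CR$ of
them meet $\{|x|<R\}$. Apply Lemma \ref{cacc} with parameter $N$ to these, and
with parameter $0$ to the rest. For $v$ in a subspace of codimension at most
$CRN^2$ we get
$$\|j_+Gv\|\le C2^{-N}\|Gv\|+C\|1_{\{|x|\ge R\}}1_{S_+}Gv\|
\le C\delta^{-2}\big(2^{-N}+e^{-R/4}\big)\|v\| .$$
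In particular $K$ is compact. Taking $N$ and $R$ to be large multiples of
$\log(2/\delta)$ and applying Lemma \ref{weyl} completes the proof. \qed

\begin{cor}\label{count}
Let $H$ be periodic, with any flux. In the discrete model it has at most
$Cn^2\log(2/\delta)$ gaps of length at least $2\delta$. In the continuous model it
has at most $C_\Gamma\log^3(2/\delta)$ such gaps in $[-M,M]$.
\end{cor}

\begin{proof}
By \cite[Sections 9.3 and 10]{CHMM}, each $K_0$ class has an integer invariant
$\varrho$ such that its trace lies in $\varrho\theta+\ints$ and its conductivity is
a fixed non-zero multiple of $\varrho$. So two gap projections with the same
conductivity have traces which differ by an integer. Different gaps have different
traces, and these lie in $[0,n]$ or in $[0,C_\Gamma]$ respectively. Now apply
Theorems \ref{disc} and \ref{cont}.
\end{proof}

\section{Range of the Hall conductivity}

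\subsection{The logarithm is optimal}
We use a network of loops in the manner of Chalker and Coddington \cite{CC}. The
point is that $m$ such networks fit into one hyperbolic lattice when their faces
are bounded by horocycles.

\begin{thm}\label{sharp}
Let $X=\{2^j(k+i):j,k\in\ints\}$ in the upper half-plane, and let $r=1$. There is
a $c>0$ such that for all integers $m\ge3$ and $l\ge1$ there is a discrete
Hamiltonian with $n=4l$, $E=0$, $\delta=c\,2^{-m}$ and $|\Ind P|=lm$.
\end{thm}

\begin{proof}
By taking direct sums we may assume $l=1$. For each residue $s$ modulo $m$ we
define a planar graph $\mathcal G_s$ with geodesic edges of length less than $1$.
For every $j\equiv s$ it contains the horizontal edges from $2^j(k+i)$ to
$2^j(k+1+i)$. For every $j\equiv s$ and every \emph{odd} $k$ it contains the
vertical path of $m$ edges from $2^j(k+i)$ down to $2^jk+2^{j-m}i$. All its
vertices have degree $2$ or $3$, and all its faces have length
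$L=2^{m+1}+2m+2\ge24$. Distinct vertical paths have distinct real parts. So each
point of $X$ is the origin of at most four directed edges in all the graphs
together, and we use these directed edges as orbitals.

On the directed edges of $\mathcal G_s$, let $I$ reverse an edge and let $O$ turn
it to the next edge with the same origin. Then $I^2=O^6=1$, and $OI$ moves each
directed edge one step around a face. Put $\beta=e^{i/2}$ and
$\alpha=e^{-i/2+i\pi/L}$, so that $|1-\alpha^6|\ge1$. The operator
$$T^{(s)}=i\,\frac{1+\alpha O}{1-\alpha O}+i\,\frac{1+\beta I}{1-\beta I}
=2i(1-\alpha O)^{-1}(1-\alpha\beta OI)(1-\beta I)^{-1}$$
is self-adjoint, has range at most $1$, and is bounded by an absolute constant.
Since $(\alpha\beta OI)^L=-1$, its inverse has norm at most $L$.

The second summand is an affine function of $I$. So the twisted operator
\eqref{Tw} is given by the same formula, with $I$ replaced by the operator $I_w$
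which has phases $w^{\pm1}$ on the edges crossing $\ell_+$. Now
$(\alpha\beta OI_w)^L$ equals $-w^{\pm1}$ on the face containing $a$, and $-1$ on
all the others. Hence $T_w$ fails to be invertible only at $w=-1$. There its
kernel is one-dimensional, and nearby $\|T_w^{-1}\|\le C_L/|1+w|$. The
corresponding eigenvalue is analytic in $t$, so it has a simple zero. By Lemma
\ref{flow} the negative spectral projection of $T^{(s)}$ has index $\pm1$.

The isometry $z\mapsto2z$ preserves orientation and carries $\mathcal G_s$ to
$\mathcal G_{s+1}$, so the sign does not depend on $s$. Take the direct sum of the
$T^{(s)}$ and of the identity on the unused orbitals, and normalise.
\end{proof}

\begin{rems*}
Moving each point of $X$ to a nearest point of an orbit $\Gamma o$ gives examples
on that orbit, with $r$ and $n/l$ depending only on $\Gamma$. They are not
periodic. In $\ints^2$ the same construction, applied to $m$ diagonal translates
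of the square grid of mesh $m$, gives index $\pm m$ with $\delta$ of order $1/m$.
\end{rems*}

\subsection{Splitting a Landau level}
Let $\cB$ be the $C^*$-algebra of invariant kernels of \cite{CHMM}. It contains
the gap projections of periodic Hamiltonians, and it is isomorphic to
$C^*_r(\Gamma,\sigma)\otimes\mathcal K$ for a multiplier $\sigma$. Its elements
commute with $u_a$ modulo compact operators, so $\Ind$ is additive on $K_0(\cB)$.

We use the theorem of Raum, Thiel and Vilalta \cite{RTV} that the twisted algebra
of a surface group is simple, has a unique trace, and has strict comparison. It
implies that if $p,p'\in\cB$ are projections with $\tr p'<\tr p$, then $p'$ is
equivalent to a subprojection of $p$.

\begin{thm}\label{all}
Let the field $d\eta$ be constant, of strength $B>1$. For every $m\in\ints$ and
$\epsilon>0$ there are a smooth $\Gamma$-invariant potential with $|V|<\epsilon$
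and an energy $E\notin\spec H$ with $|E-B|<\epsilon$, such that
$\sigma_H(P)=2(g-1)m$.
\end{thm}

\begin{proof}
The bottom of the spectrum of $\nabla^*\nabla$ is an isolated eigenvalue $B$
\cite{Com}. Its eigenspace is a weighted Bergman space. In the disc, with a
suitable gauge and orientation, the eigenprojection has kernel
$$P_0(w,z)=\tfrac{2B-1}{4\pi}(1-|z|^2)^Bk_z(w),\qquad
k_z(w)=(1-|w|^2)^B(1-\bar zw)^{-2B},$$
where $|z|$ and $|w|$ now denote Euclidean moduli. Thus
$\tr P_0=(2B-1)(g-1)>1$. Also $\Ind P_0=\pm1$, since $P_0u_oP_0$ is a compact
perturbation of a weighted shift.

Write $U_\gamma$ for the magnetic translations, and put
$$\Theta(\xi,\xi')=\sum_{\gamma\in\Gamma}|U_\gamma\xi\rangle\langle U_\gamma\xi'|,
\qquad\|\xi\|_*=\sum_{\gamma\in\Gamma}\|1_{\gamma\mathcal F}\xi\| .$$
Then $\|\Theta(\xi,\xi')\|\le\|\xi\|_*\|\xi'\|_*$, and the operators
$\Theta(\xi,\xi')$ with compactly supported $\xi,\xi'$ span a dense subspace of
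$\cB$.

1. If $\xi$ is a unit vector supported in $\mathcal F$, then $e=\Theta(\xi,\xi)$
is a projection of trace $1$. Its index is $0$, because $eu_oe$ is diagonal. So
some class $\pm m[P_0]+k[e]$ has index $m$ and trace in $(0,1]$. By strict
comparison this class is represented by a projection, and by strict comparison
again it is represented by a projection $Q\le P_0$.

2. The operators $P_0WP_0$, with $W$ smooth and invariant, are norm dense in
$P_0\cB P_0$. We prove this by Berezin's polarisation argument (cf.\ \cite{Ra}).
Since $B>1$, the map $z\mapsto k_z$ is antiholomorphic for the norm
$\|\cdot\|_*$. For compactly supported $\xi$, the vector $P_0\xi$ is an integral
of the $k_z$. Hence the $\Theta(k_z,k_w)$ span a dense subspace of $P_0\cB P_0$.
Moreover $P_0WP_0$ is a constant multiple of
$$\int_{\mathcal F}W(z)(1-|z|^2)^{2B}\,\Theta(k_z,k_z)\,dz .$$
A continuous functional which annihilates all these operators vanishes on
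$\Theta(k_z,k_z)$ for $z$ in an open set. Its value on $\Theta(k_z,k_w)$ is
antiholomorphic in $z$ and holomorphic in $w$, and so vanishes identically. The
Hahn--Banach theorem now gives the density.

3. Choose a real $W$ with $\|P_0WP_0+Q\|\le1/4$, and put $Y_t=tW-(1-t)Q$ for
$0\le t\le1$. At the energy $E=B-s/2$, the Schur complement of
$\nabla^*\nabla+sY_t-E$ on the range of $P_0$ is $s(P_0Y_tP_0+\tfrac12)+O(s^2)$.
For small $s>0$ this is invertible for every $t$. The spectral projections below
$E$ therefore form a norm continuous path, which starts at $Q$. Take $V=sW$ and
apply Proposition \ref{area}.
\end{proof}

\section{The Harper operator and the Ten Dry Martini Problem}

Consider the graph of the regular tiling of $\hyp$ by $p$-gons, with $q$ at each
vertex. A \emph{Harper operator} on it is a self-adjoint $H$ with $|H(x,y)|=1$ on
the edges and $H(x,y)=0$ otherwise, such that the product of the $H(x,y)$ around
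every positively oriented face is $e^{2\pi i\theta}$. It is determined by $\theta$
up to gauge equivalence. The Cayley graph of $\Gamma$ for its standard generators
is the case $p=q=4g$, and there $H$ is the operator $H_\tau$ of \cite{CHMM}.

\begin{thm}\label{harper}
Let $p,q\ge8$ and let $\theta$ be any real number. The spectrum of the Harper
operator is an interval. It is purely absolutely continuous, and the density of
states is at most $1/\pi$.
\end{thm}

\begin{cor}
The Discrete Ten Dry Martini conjecture of \cite{CHMM} is false for every genus
$g\ge2$ and every irrational flux. For every flux, the Hall conductivity of
$H_\tau$ vanishes at all energies outside the spectrum.
\end{cor}

We use a Schur complement recursion over layers, as in \cite{FHS}. On a tree it
would close up to a quadratic equation. Here the faces introduce errors, and the
symmetry of the tiling will prevent them from accumulating.

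\subsection{The layers}
A simply connected planar map is determined by its constant face and vertex
degrees, so we may build the tiling outwards from a bi-infinite path $C_0$. For
$n\ge1$ the layer $C_n$ consists of two bi-infinite paths, one on each side of
$C_0$. All other edges join a \emph{parent} in $C_n$ to a \emph{child} in
$C_{n+1}$, according to the following rules.
\begin{enumerate}
\item Each vertex has at most one parent. It has $q-3$ children if it has a
parent, and $q-2$ otherwise. A vertex of $C_0$ has at least three children on
each side.
\item Children occur in the same order as their parents. Consecutive children are
$p-2\ge6$ steps apart if they have the same parent, and $p-3\ge5$ steps apart if
they have adjacent parents.
\end{enumerate}
We write $|x-y|$ for distance along a layer, infinite between its two components.
We choose a gauge in which $H$ restricts to the adjacency operator $A$ on each
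layer. Let $\Pi$ be the projection onto the vertices which have a parent, let
$k(x)$ be the number of children of $x$, and let
$T_n:\ell^2(C_{n+1})\to\ell^2(C_n)$ be the corresponding block of $H$. Then
$T_nT_n^*=k$.

For $\im z>0$ put $G=(z-H)^{-1}$. The orientation preserving automorphisms of the
tiling are transitive on directed edges, and they preserve $H$ up to gauge. So
there are functions $f(z)$ and $\zeta(z)$ with
$$G(x,x)=f,\qquad H(x,y)G(y,x)=f\zeta$$
for all adjacent $x,y$. The equation $(z-H)G=1$ gives $1/f=z-q\zeta$. By the Schur
complement formula $\zeta$ is the Cauchy transform of a probability measure, so
$\im\zeta<0$ and $|\zeta|\le1/\im z$. Define $\alpha$, $\omega$ and $\lambda$ by
$$\alpha=z-(q-2)\zeta=\omega+\omega^{-1},\qquad|\omega|<1,\qquad
\lambda=\frac{\omega}{1-\omega^2}.$$
Then $(\alpha-A)^{-1}=\lambda K_\omega$, where $K_s(x,y)=s^{|x-y|}$. In particular
$|\lambda|\le1/\im\alpha\le1/\im z$. If $\psi$ is bounded and $(\alpha-A)\psi=v$ to
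the right of $x$, then summation by parts gives
\begin{equation}\label{half}
\psi(x+1)-\omega\psi(x)=\sum_{i\ge1}\omega^iv(x+i).
\end{equation}

Restrict $H$ to $\bigcup_{j\ge n}C_j$, and let $R_n$ be the compression of its
resolvent to $C_n$. Put $\Sigma_n=T_nR_{n+1}T_n^*$ and $F_n=\Sigma_n-\zeta k$. The
Schur complement formula reads
\begin{equation}\label{ric}
R_n^{-1}=z-A-\Sigma_n=\alpha-A+\zeta\Pi-F_n .
\end{equation}
Let $\psi^x=G(\cdot,x)/f$, and let $\psi_n^x$ be its restriction to $C_n$. If $x$
lies in $C_0\cup\dots\cup C_n$, then
\begin{equation}\label{prop}
\psi^x_{n+1}=R_{n+1}T_n^*\psi^x_n,\qquad T_n\psi^x_{n+1}=\Sigma_n\psi^x_n .
\end{equation}
For $x\in C_n$, the left side of the second equation takes the value $k(x)\zeta$
at $x$. This gives the identity which keeps the errors under control:
\begin{equation}\label{key}
(F_n\psi_n^x)(x)=0 .
\end{equation}

\subsection{The main estimate}
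Put $\nu_0=2$ and $\nu_n=1$ for $n\ge1$, and write $t_+=\max(t,0)$. Consider the
following two sets of inequalities, required for all $n$ and all $x,x'\in C_n$:
\begin{gather*}
|\zeta|\le0.415,\quad|\zeta-\omega|\le0.025,\quad
|\lambda F_n(x,x')|\le0.0045\,\nu_n\,100^{-(|x-x'|-1)_+};\tag{H}\\
|\zeta|\le0.414,\quad|\zeta-\omega|\le0.023,\quad
|\lambda F_n(x,x')|\le0.00444\,\nu_n\,125^{-(|x-x'|-1)_+}.\tag{H$'$}
\end{gather*}

\begin{lemma}\label{boot}
At any $z$ with $\im z>0$, {\rm(H)} implies {\rm(H$'$)}.
\end{lemma}

\begin{proof}
Put $\rho=0.44$ and $\kappa=0.45$, so that $|\omega|\le\rho$ and
$\kappa^5<0.0185$. The absolute row and column sums of $\lambda F_n$ are at most
$0.0136\,\nu_n$. Inequalities and absolute values of matrices are understood
entrywise.

1. \emph{Decay along a layer.} Let $n\ge1$. Then $(\alpha-A-F_n)^{-1}=\lambda L$,
where $L=\sum_{j\ge0}(K_\omega\lambda F_n)^jK_\omega$. Since
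$\kappa^{|i+j|}+\kappa^{|i-j|}\le(\kappa^j+\kappa^{-j})\kappa^{|i|}$, we have
$$|\lambda F_n|K_\kappa\le
0.0045\Big(1+\sum_{j\ge1}100^{1-j}(\kappa^j+\kappa^{-j})\Big)K_\kappa
\le0.017K_\kappa .$$
The resolvent identity for $A$ gives $cK_\kappa=K_\rho+\varphi\,K_\rho\,cK_\kappa$,
where
$$c=\frac{\rho^{-1}-\rho}{\kappa^{-1}-\kappa}<1.035,\qquad
\varphi=\frac{\rho+\rho^{-1}-\kappa-\kappa^{-1}}{\rho^{-1}-\rho}>0.022 .$$
By induction on the partial sums,
$\sum_j(K_\rho|\lambda F_n|)^jK_\rho\le cK_\kappa$. Therefore
$$|L|\le1.035K_\kappa,\qquad|L(x,x)-1|\le0.035 .$$

2. \emph{The off-diagonal entries of $F_n$.} On the range of $\Pi$ in a layer
$n\ge1$, put $N=\zeta\omega\Pi L\Pi-\omega^2$. From \eqref{ric},
\begin{equation}\label{RP}
R_n\Pi=\omega L\Pi(1+N)^{-1},\qquad
\zeta\,\Pi R_n\Pi=1-(1-\omega^2)(1+N)^{-1}.
\end{equation}
Let $Z(y,y')=\kappa^{|y-y'|}$ for distinct children $y,y'$, and $Z(y,y)=0$. Its
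row sums are at most $0.038$. The diagonal entries of $N$ are
$\omega(\zeta-\omega)+\zeta\omega(L(y,y)-1)$, of modulus at most $0.018$. Its
off-diagonal part is bounded by $1.035|\zeta\omega|Z\le0.19Z$. Expanding
$(1+N)^{-1}$ about its diagonal, we find for $y\ne y'$ that
$$|\lambda R_n(y,y')|=\Big|\frac\omega\zeta(1+N)^{-1}(y,y')\Big|
\le\frac{1.035\rho^2}{0.982^2}\,(Z+Z')(y,y')\le0.208\,(Z+Z')(y,y'),$$
where $Z'=\sum_{j\ge2}0.2^{\,j-1}Z^j$.

Let $\iota(y,y')$ be the number of steps from $y$ to $y'$ in the ordered list of
children. In the submultiplicative norm
$\sup_y\sum_{y'}5^{\iota(y,y')}|Z(y,y')|$, the matrix $Z$ has norm at most
$0.204$. Hence $Z'$ has norm at most $0.0087$.

Now let $x,x'$ lie in any layer, with $|x-x'|=s\ge1$. On one side, number their
children $y_i$ and $y'_{i'}$ by $i,i'\ge0$, starting from the facing ends. Then
$$|y_i-y'_{i'}|\ge5+6i+6i'+17(s-1),\qquad\iota(y_i,y'_{i'})\ge1+i+3(s-1).$$
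The sum of $Z$ over these pairs is at most
$\kappa^{5+17(s-1)}(1-\kappa^6)^{-2}\le0.0189\cdot125^{1-s}$. The sum of $Z'$ is
at most $0.0087\cdot\frac14\cdot125^{1-s}\le0.0022\cdot125^{1-s}$. There are
$\nu_n$ sides, so for every $n\ge0$
\begin{equation}\label{off}
|\lambda F_n(x,x')|\le0.208\cdot0.0211\,\nu_n125^{1-s}
\le0.0044\,\nu_n125^{1-s}.
\end{equation}

3. \emph{The Green function.} We claim that $|\psi^x(y)|\le1/2$ whenever $y\ne x$.
By symmetry we may take $x\in C_0$. Away from $x$ we have
$(\alpha-A)\psi^x_0=F_0\psi^x_0$. Note that
$\omega^i=(1-\omega^2)\omega^{i-1}\lambda$. So by \eqref{half} and its mirror
image, every $y\ne x$ in $C_0$ satisfies
$$|\psi^x(y)|\le\Big(\rho+\frac{1+\rho^2}{1-\rho}\cdot0.0272\Big)
\|\psi_0^x\|_\infty\le0.498\,\|\psi^x_0\|_\infty .$$
Hence $\|\psi_0^x\|_\infty=\psi^x(x)=1$, and the claim holds on $C_0$. The row sums
of $K_\kappa\Pi$ are at most $1.038$, and those of $|N|$ at most $0.026$. By
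\eqref{RP}, those of $|R_n\Pi|$ are at most $0.44\cdot1.035\cdot1.038/0.974<1/2$.
The claim follows on the other layers from \eqref{prop}.

4. \emph{The diagonal entries of $F_n$.} By \eqref{key}, \eqref{off} and step 3,
$$|\lambda F_n(x,x)|\le\tfrac12\cdot2\cdot0.0044\,\nu_n\cdot\tfrac{125}{124}
\le0.00444\,\nu_n .$$

5. \emph{Comparison of $\zeta$ and $\omega$.} Take a child $x\in C_1$ such that the
next child to its right has the same parent, and put $\psi=\psi^x$. Then
$\psi(x)=1$ and $\psi(x+1)=\zeta$. To the right of $x$,
$$(\alpha-A)\psi_1=F_1\psi_1+(T_0^*\psi_0-\zeta\Pi\psi_1).$$
The bracket is supported on children, the first of which is at least six steps
from $x$. By step 3 it has modulus at most $0.71$. Also
$|\lambda F_1\psi_1(x+i)|\le0.0068+0.00225\cdot100^{1-i}$. So \eqref{half} gives
$$|\zeta-\omega|\le(1+\rho^2)\Big(\frac{0.0068}{1-\rho}
+\frac{0.00225}{1-\rho/100}\Big)+\frac{0.71\rho^6}{1-\rho^5}
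\le0.0172+0.0053<0.023 .$$

6. \emph{The bound on $\zeta$.} Suppose that $|\zeta|\ge0.414$. Then
$0.391\le|\omega|\le0.44$, so $|\alpha|$ and $|\lambda|^{-1}$ are at most $2.95$.
Hence the operator norm of $F_n$ is at most $0.041$ for $n\ge1$. Let $\psi=\psi^x$
with $x\in C_0$, and for $n\ge1$ put
$$b_n^2=\|T_n^*\psi_n\|^2\ge5\|\Pi\psi_n\|^2+6\|(1-\Pi)\psi_n\|^2 .$$
By \eqref{prop},
$\langle T_n^*\psi_n,\psi_{n+1}\rangle=\zeta b_n^2+\langle\psi_n,F_n\psi_n\rangle$.
Therefore
$$\|\Pi\psi_{n+1}\|\ge(0.414-0.041/5)\,b_n=0.4058\,b_n .$$
For a child $y\in C_{n+1}$, the equation at its two neighbours reads
$$\psi(y)=\alpha\psi(y\pm1)-\psi(y\pm2)-(F_{n+1}\psi_{n+1})(y\pm1).$$
The vertices $y\pm1$ and $y\pm2$ are not children, and they are all distinct as $y$
varies. Taking $\ell^2$ norms over $y$ and the sign, we obtain
$$\sqrt2\,\|\Pi\psi_{n+1}\|\le3.115\,\|(1-\Pi)\psi_{n+1}\|+0.041\,\|\psi_{n+1}\| .$$
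It follows that $\|(1-\Pi)\psi_{n+1}\|\ge0.435\,\|\Pi\psi_{n+1}\|$, and so
$$b_{n+1}^2\ge(5+6\cdot0.435^2)\cdot0.4058^2\,b_n^2\ge b_n^2 .$$
But $b_1>0$, and $b_n\to0$ because $\psi$ is square summable. This contradiction
completes the proof.
\end{proof}

\begin{prop}\label{allz}
The inequalities {\rm(H)} hold throughout the upper half-plane.
\end{prop}

\begin{proof}
Send each vertex of $C_{j+1}$ to the parent of the nearest child at or before it.
Iterating, we retract $\bigcup_{j\ge n}C_j$ onto $C_n$ without increasing
distances. So every path which contributes to the Neumann series for
$\Sigma_n(x,x')$ has length $l\ge\max(2,|x-x'|)$, and the paths of length $l$
contribute at most $q^l|z|^{1-l}$. Since $\zeta$, $\omega$ and $\lambda$ tend to
zero as $\im z\to\infty$, (H) holds on some half-plane $\im z\ge\epsilon$.

Let $\epsilon_0$ be the infimum of such $\epsilon$, and suppose that
$\epsilon_0>0$. By continuity and Lemma \ref{boot}, (H$'$) holds on
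$\im z\ge\epsilon_0$. The functions $\zeta$, $\zeta-\omega$ and
$\lambda F_n(x,x')$ are holomorphic. On $\im z\ge\epsilon_0/2$ they are bounded by
a constant $\Lambda$ which does not depend on $n$, $x$ or $x'$.

By the three lines theorem, a bound $b$ from (H$'$) gives the bound
$b^{1-s}\Lambda^s$ on the line $\im z=\epsilon_0(1-s/2)$. For all small $s$ we have
$125^{1-s}\ge100$, and these bounds imply (H). This contradicts the definition of
$\epsilon_0$.
\end{proof}

\subsection{Proof of Theorem \ref{harper}}
By Proposition \ref{allz},
$$|1/f|=|\alpha-2\zeta|\ge0.44^{-1}-0.44-0.83>1$$
in the upper half-plane. So the spectral measure of every vertex is absolutely
continuous, with density at most $1/\pi$.

It remains to show that if $E\notin\spec H$ is real, then $E-H$ is semi-definite.
Let $z=E+i\epsilon$ with $\epsilon\downarrow0$. Then $f$ has a real limit, which is
non-zero because $1/f=z-q\zeta$ is bounded. So $\zeta$, $\alpha$ and $\omega$ have
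real limits. In the limit $|\alpha|\ge2.71$ and $|\lambda|^{-1}\le|\alpha|$.

Suppose that the limit of $\alpha$ is positive. In the limit we have
$\alpha-2-0.415-0.0272\,\alpha>0.2$. So \eqref{ric} shows that
$\re R_n^{-1}\ge0.2$ as an operator for small $\epsilon$, and hence $\|R_n\|\le5$.

Given $v\in\ell^2(C_n)$, apply to it the resolvent of $H$ restricted to
$\bigcup_{j\ge n}C_j$, and extend the result by zero to a function $u$. Then
$(z-H)u=v-T_{n-1}R_nv$, where $T_{-1}=0$. Consequently
$$|\im\langle v,R_nv\rangle|=\epsilon\|u\|^2
\le\epsilon\|G\|^2(1+5\sqrt q)^2\|v\|^2 ,$$
and so $\|R_n-R_n^*\|\to0$.

For a finitely supported $\phi$ with restrictions $\phi_n$ to the layers,
\eqref{ric} gives the finite sum
$$\langle\phi,(z-H)\phi\rangle=\sum_{n\ge0}
\big\langle\phi_n-R_n^*T_{n-1}^*\phi_{n-1},\;
R_n^{-1}(\phi_n-R_nT_{n-1}^*\phi_{n-1})\big\rangle .$$
Replacing $R_n^*$ by $R_n$ changes each term by $o(1)$ and makes its real part
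non-negative. Letting $\epsilon\to0$ we obtain $E-H\ge0$. If the limit of $\alpha$
is negative, the same argument gives $E-H\le0$. Thus $E$ does not lie between two
points of the spectrum. \qed

\medskip

Theorems \ref{sharp} and \ref{all} show that a bound independent of the gap needs
both periodicity and a finite number of orbitals. We expect these two conditions
to be enough, but we have not been able to prove it.

\begin{conj*}
For periodic Hamiltonians in the discrete model, $|\Ind P|\le Cn$.
\end{conj*}

By the proof of Corollary \ref{count}, this would show that every periodic finite
range Hamiltonian on the hyperbolic plane has finitely many gaps, whatever the
flux.

\end{document}
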